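\documentclass[12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Nodal Intersections of Toral Eigenfunctions\\ and Local Weak Limits along Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove the conjecture of Bourgain and Rudnick on nodal intersections: on a flat two-torus, a real eigenfunction of large frequency $\lambda$ changes sign at least $c\lambda$ times along any fixed $C^2$ curve which is not a geodesic. On an arc of pinched curvature, $c$ can be taken to be an absolute multiple of the width of the arc, and this is optimal. The proof uses local weak limits whose base point is drawn at random on the curve. To show that these limits do not vanish, we prove that the $L^4$ norm of an eigenfunction on a curved arc is bounded uniformly in the eigenvalue. We need no bound on the number of lattice points in arcs of length $\sqrt\lambda$.
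\end{abstract}

\section{Introduction}
On a surface, the nodal set of a Laplace eigenfunction of eigenvalue $\lambda^2$ passes within distance $O(1/\lambda)$ of every point. One therefore expects it to cross a fixed curve about $\lambda$ times. Upper bounds of this order hold for many analytic curves \cite{TZ}. Lower bounds are harder, since the eigenfunction could be very small on most of the curve, or its nodal lines could run parallel to it. The reader can consult \cite{GRS,KKL,Zenz} for these difficulties on the modular surface. Even on the square torus, where random eigenfunctions do behave as expected \cite{RW}, the lower bound of order $\lambda$ for \emph{every} eigenfunction has, to our knowledge, remained open.

In this paper, we prove this lower bound. Let $\T=\R^2/\Gamma$ be a flat torus, and let $\Lambda=\{\mu\in\R^2;\ \mu\cdot\Gamma\subset2\pi\Z\}$. The solutions of $-\Delta\phi=\lambda^2\phi$ on $\T$ are the functions
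\begin{equation}\label{eq:eigen}
\phi(x)=\sum_{\mu\in\cE}a_\mu e^{i\mu\cdot x},\qquad \cE:=\{\mu\in\Lambda;\ |\mu|=\lambda\}.
\end{equation}
We view them as functions on $\R^2$, and we write $\|\phi\|^2=\sum|a_\mu|^2$ for the mean square of $\phi$. A curve $\cC$ is given by a $C^2$ map $\gamma:[0,L]\to\R^2$ of unit speed, with tangent $\tau=\gamma'$ and curvature $\kappa$. For a real $\phi$, we denote by $N_\cC(\phi)$ the number of sign changes of $\phi\circ\gamma$. It is at most the number of zeros of $\phi\circ\gamma$.

\subsubsection*{The conjecture of Bourgain and Rudnick}
On the square torus, Bourgain and Rudnick \cite{BR12} showed that the $L^2$ norm of $\phi$ on a curve of nowhere vanishing curvature is comparable to $\|\phi\|$. If the curve is analytic, they also showed that the number of zeros on it lies between $c_\varepsilon\lambda^{1-\varepsilon}$ and $C\lambda$. In \cite{BR15}, they proposed the following.

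\begin{conjecture}[Bourgain--Rudnick]
Let $\cC$ be a smooth curve on the square torus, with nowhere vanishing curvature. There exists $c>0$ such that every real eigenfunction of large frequency $\lambda$ has at least $c\lambda$ zeros on $\cC$.
\end{conjecture}

They obtained the lower bound $c\lambda B_\lambda^{-5/2}$, where $B_\lambda$ is the largest number of points of $\cE$ on an arc of length $\sqrt\lambda$. It is known that $B_\lambda=O(\log\lambda)$, which gives $c\lambda(\log\lambda)^{-5/2}$. The conjecture would follow from the boundedness of $B_\lambda$, which is itself a conjecture of Cilleruelo and Granville \cite{CG}. We shall not estimate $B_\lambda$ at all.

We say that $\cC$ is a \emph{pinched arc} if, for some $\kappa_0>0$, we have
\begin{equation}\label{eq:pinched}
\kappa_0\le|\kappa|\le2\kappa_0,\qquad \kappa_0L\le\tfrac12 .
\end{equation}
These are essentially the regular arcs of \cite{BR11}. The width of such an arc is comparable to $\kappa_0L^2$.

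\begin{theorem}\label{th:main}
There exists an absolute constant $c_0>0$ with the following property. For any flat two-torus and any pinched arc $\cC$, there exists $\lambda_0$ such that every non-zero real eigenfunction of frequency $\lambda\ge\lambda_0$ satisfies
$$N_\cC(\phi)\ge c_0\,\kappa_0L^2\,\lambda .$$
\end{theorem}

Plane waves show that the right-hand side is optimal, up to the value of $c_0$ (see Section \ref{subsec:examples}). A $C^2$ curve which is not straight contains a pinched arc. We thus obtain the conjecture, in a stronger form.

\begin{corollary}\label{cor:main}
Let $\cC$ be a $C^2$ curve on a flat two-torus. There exists $c>0$ such that $N_\cC(\phi)\ge c\lambda$ for all non-zero real eigenfunctions of large frequency if and only if $\cC$ is not a geodesic segment.
\end{corollary}

\subsubsection*{A uniform $L^4$ restriction theorem}
By a theorem of Zygmund \cite{Zyg}, the $L^4$ norm of $\phi$ on the torus is bounded by a constant times $\|\phi\|$. On a curved arc, the bound of \cite{BR15} is $CB_\lambda^{1/4}\|\phi\|$, and this is where the loss in their count comes from. We remove it, for all measures with some Fourier decay.

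\begin{theorem}\label{th:L4}
Let $\nu$ be a probability measure on $\R^2$ such that $|\widehat\nu(\eta)|\le A|\eta|^{-\beta}$ for some $A,\beta>0$ and all $\eta\ne0$. There exists $\lambda_0=\lambda_0(\T,A,\beta)$ such that every real or complex eigenfunction of frequency $\lambda\ge\lambda_0$ satisfies
$$\int|\phi|^4\dd\nu\le100\,\|\phi\|^4 .$$
\end{theorem}

As in \cite{BR15}, the question is how the sums $\mu+\mu'$ of two points of $\cE$ can cluster. Our new observation is that the primitive vector in the direction of $\mu+\mu'$ essentially divides $\mu$. Hence, when many sums are close to each other, almost all of them point in one rational direction of small height, and the corresponding pairs are mirror images in that direction. Such pairs are harmless. The comparison of pairwise common divisors in this argument is borrowed from Cilleruelo and C\'ordoba \cite{CC}, who applied it to the lattice points themselves.

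\subsubsection*{Local weak limits along a curve}
To pass from moments to sign changes, we use the local weak limits introduced by Ingremeau \cite{Ing} (see also \cite{ABLM}, and \cite{Bou,BW} for the earlier de-randomisation of toral eigenfunctions). The idea of \cite{Ing} is to rescale an eigenfunction to its wavelength around a random point, and to take a limit in law. An open event of positive limiting probability then occurs on a positive proportion of wavelength-sized cells.

We draw the point on $\cC$ instead of the whole surface. The restriction of the limit to the tangent line is then a stationary process. Theorem \ref{th:L4} prevents it from vanishing, and the curvature prevents its spectrum from concentrating at zero, so it has to change sign.

For smooth curves on the square torus, the conjecture also follows from Theorem \ref{th:L4} and the reduction made in \cite{BR15}. The argument by local weak limits is self-contained, and it gives the universal constant of Theorem \ref{th:main}.

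\subsubsection*{Organisation of the paper}
In Section \ref{sec:construction}, we define local weak limits along a curve, and we compute two examples. Section \ref{sec:arith}, which is independent of the rest of the paper, contains the proof of Theorem \ref{th:L4}. In Section \ref{sec:moments}, we estimate the moments and the spectrum of the limits. We prove Theorem \ref{th:main} in Section \ref{sec:nodal}. Two elementary estimates on curved arcs are proved in Appendix \ref{sec:app}.

\section{Construction of local weak limits along a curve}\label{sec:construction}
In this section, $\cC$ is a curve with nowhere vanishing curvature, and $(\phi_n)$ is a sequence of real eigenfunctions with frequencies $\lambda_n\to\infty$, such that $\sup_n\|\phi_n\|<\infty$.

\subsection{Local measures on a curve}
Following \cite{Ing}, we write
$$FP:=\{f\in C^\infty(\R^2;\R);\ -\Delta f=f\}.$$
With the topology of locally uniform convergence, this is a Polish space. Let $B_R$ be the disc of radius $R$ about the origin. By elliptic regularity, we have
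\begin{equation}\label{eq:elliptic}
\|f\|_{C^1(B_R)}\le C_R\|f\|_{L^4(B_{R+1})}\qquad\text{for all }f\in FP .
\end{equation}

\begin{definition}
For $s\in[0,L]$, we define $\tilde\phi_{s,n}\in FP$ by $\tilde\phi_{s,n}(y):=\phi_n(\gamma(s)+y/\lambda_n)$. The \emph{local measure of $\phi_n$ along $\cC$} is the probability measure on $[0,L]\times FP$ given by
$$LM_\cC(\phi_n):=\frac1L\int_0^L\delta_{(s,\tilde\phi_{s,n})}\dd s .$$
\end{definition}

We keep the base point $s$, since we need to remember the tangent direction $\tau(s)$. By Taylor's formula, we have
\begin{equation}\label{eq:taylor}
\lambda_n\big(\gamma(s+r/\lambda_n)-\gamma(s)\big)=r\tau(s)+O(r^2/\lambda_n).
\end{equation}

\subsection{Existence and invariance of the limits}
\begin{lemma}\label{lem:tight}
For each $R>0$, we have
\begin{equation}\label{eq:UI}
\sup_n\int\|f\|^4_{C^1(B_R)}\dd LM_\cC(\phi_n)<\infty .
\end{equation}
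In particular, the sequence $LM_\cC(\phi_n)$ is tight.
\end{lemma}
\begin{proof}
For each $y\in\R^2$, the function $x\mapsto\phi_n(x+y/\lambda_n)$ is an eigenfunction with the same frequency and norm as $\phi_n$. By Lemma \ref{lem:vdC}, Theorem \ref{th:L4} applies to the normalised arc length on $\cC$. Hence, for $n$ large and for all $y$,
$$\frac1L\int_0^L|\tilde\phi_{s,n}(y)|^4\dd s\le100\|\phi_n\|^4 .$$
We integrate over $y\in B_{R+1}$ and use (\ref{eq:elliptic}) to get (\ref{eq:UI}).

By Markov's inequality, given $\varepsilon>0$, we can choose $(A_k)_{k\geq 1}$ so that the set
$$\{f\in FP;\ \|f\|_{C^1(B_k)}\le A_k\text{ for all }k\}$$
has probability at least $1-\varepsilon$ under each $LM_\cC(\phi_n)$. This set is compact, by the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{definition}
A \emph{local weak limit of $(\phi_n)$ along $\cC$} is a weak accumulation point of the sequence $LM_\cC(\phi_n)$.
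\end{definition}

Such limits exist, by Prokhorov's theorem. Thanks to (\ref{eq:UI}), the convergence extends to continuous functionals which are $O(1+\|f\|^2_{C^0(B_R)})$ for some $R$.

\begin{lemma}\label{lem:invariance}
Every local weak limit along $\cC$ is invariant under the flow
$$T_r(s,f):=\big(s,f(\cdot+r\tau(s))\big),\qquad r\in\R .$$
\end{lemma}
\begin{proof}
Fix $r$, and let $\Phi$ be a bounded continuous function on $[0,L]\times FP$. We may discard the values of $s$ which lie within $|r|/\lambda_n$ of an endpoint. Up to $o(1)$, the average of $\Phi(s,\tilde\phi_{s,n})$ then equals that of $\Phi(s+r/\lambda_n,\tilde\phi_{s+r/\lambda_n,n})$.

By (\ref{eq:taylor}), the function $\tilde\phi_{s+r/\lambda_n,n}$ is the translate of $\tilde\phi_{s,n}$ by $r\tau(s)+O(1/\lambda_n)$. Translation is jointly continuous on $\R^2\times FP$. Therefore
$$\Phi(s+r/\lambda_n,\tilde\phi_{s+r/\lambda_n,n})-\Phi\big(T_r(s,\tilde\phi_{s,n})\big)\longrightarrow0,$$
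uniformly over the $s$ for which $\tilde\phi_{s,n}$ lies in a given compact set. By tightness, $\Phi$ and $\Phi\circ T_r$ have the same integral in the limit.
\end{proof}

If $m$ is a local weak limit, we write $\E$ for the expectation under $m$, and we call
\begin{equation}\label{eq:X}
X(r):=f(r\tau(s)),\qquad r\in\R,
\end{equation}
the \emph{tangential process} of $m$. By Lemma \ref{lem:invariance}, it is stationary.

\subsection{Two examples}\label{subsec:examples}
\subsubsection*{A plane wave}
Given a unit vector $\theta$, choose $\mu_n\in\Lambda$ with $|\mu_n|\to\infty$ and $\mu_n/|\mu_n|\to\theta$. Let $\phi_n(x)=\cos(\mu_n\cdot x)$. By Lemma \ref{lem:vdC} and Weyl's criterion, the local weak limit is the law of $(s,y\mapsto\cos(\theta\cdot y+u))$, where $(s,u)$ is uniform in $[0,L]\times\R/2\pi\Z$.

On a pinched arc, $\mu_n\cdot\gamma$ has at most two intervals of monotonicity. Hence
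$$N_\cC(\phi_n)\le\frac1\pi\int_0^L|\mu_n\cdot\tau(s)|\dd s+2 .$$
If $\theta$ is normal to $\cC$ at its midpoint, then $|\theta\cdot\tau(s)|\le2\kappa_0|s-L/2|$, so that
$$\limsup_{n\to\infty}\frac{N_\cC(\phi_n)}{\lambda_n}\le\frac{\kappa_0L^2}{2\pi}.$$
This shows that Theorem \ref{th:main} is optimal. On a straight segment with normal $\theta$, the same count gives $N_\cC(\phi_n)=o(\lambda_n)$, which is the ``only if'' part of Corollary \ref{cor:main}.

\subsubsection*{Two close frequencies}
On $\R^2/2\pi\Z^2$, let $\phi_n(x)=\sin(x_2)\cos(nx_1)$. The local weak limit is now the law of $(s,y\mapsto\sin(\gamma_2(s))\cos(y_1+u))$. Its amplitude depends on $s$, and it is much smaller than $\|\phi_n\|$ if $\cC$ is a short arc near $\{x_2=0\}$. To obtain absolute constants, we will therefore normalise eigenfunctions by their size on the arc.

\section{Sums of two lattice points on a circle}\label{sec:arith}
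In this section, we prove Theorem \ref{th:L4}. We identify $\R^2$ with $\C$, and we take $\lambda$ large in terms of $\Lambda$.

\subsubsection*{Reminder on lattice points on circles}
The following observation is due to Jarn\'ik \cite{Jar}.

\begin{lemma}\label{lem:Jarnik}
A set of diameter at most $2\lambda^{0.3}$ contains at most two points of $\cE$.
\end{lemma}
\begin{proof}
Three distinct points of $\cE$ span a triangle whose area is at least half the covolume of $\Lambda$. The product of its sides is $4\lambda$ times its area. Its longest side is therefore at least $c\lambda^{1/3}$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Either $|\cE|\le4$ for all $\lambda$, or a similarity maps $\Lambda$ into the ring of integers $\cO$ of an imaginary quadratic field. In both cases, $|\cE|=O_\varepsilon(\lambda^\varepsilon)$ for all $\varepsilon>0$.
\end{lemma}
\begin{proof}
Let $(e_1,e_2)$ be a basis of $\Lambda$, and let $q(k,l)=|ke_1+le_2|^2$. If $|\cE|>4$ for some $\lambda$, then $\cE$ contains three pairwise non-parallel vectors. The three equations $q(k,l)=\lambda^2$ which they satisfy form an invertible linear system, with integer matrix, in the coefficients of $q$. Hence $q$ is proportional to an integral form $ak^2+bkl+cl^2$.

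The number $\zeta=e_2/e_1$ then satisfies $a\zeta^2-b\zeta+c=0$. So $a\zeta$ is an imaginary quadratic integer, and $(a/e_1)\Lambda\subset\cO$. Finally, the number of elements of $\cO$ with a given norm is at most six times the number of divisors of this norm.
\end{proof}

If $|\cE|\le4$, then $|\phi|\le2\|\phi\|$, and Theorem \ref{th:L4} is clear. Otherwise, we apply the similarity, which only changes the constant $A$. We then enlarge the lattice, which only enlarges the class of functions (\ref{eq:eigen}). Until the end of this section, we may thus suppose that
$$\Lambda=\cO=\Z+\Z\varpi,\qquad\text{and we set }\mathfrak d:=\varpi-\bar\varpi .$$

Each $z\in\cO\setminus\{0\}$ can be written uniquely as a positive integer times a primitive vector $v(z)$. The covolume of $\cO$ is larger than $1/2$. Hence two non-parallel vectors $v,v'\in\cO$ satisfy
\begin{equation}\label{eq:angle}
|\sin\angle(v,v')|\ge\frac1{2|v||v'|}.
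\end{equation}

If $\mu,\mu'\in\cE$, the vectors $z=\mu+\mu'$ and $w=\mu-\mu'$ are orthogonal, and $|z|^2+|w|^2=4\lambda^2$. When $z\ne0$, it determines the unordered pair $\{\mu,\mu'\}$, and $\mu'$ is the mirror image of $\mu$ in the line $\R z$.

\subsubsection*{Clusters of sums}
\begin{lemma}\label{lem:divides}
Let $\mu,\mu'\in\cE$ with $z=\mu+\mu'\ne0$. Then $v(z)$ divides $\mathfrak d\mu$ in $\cO$. In particular, it divides $\mathfrak d\lambda^2$.
\end{lemma}
\begin{proof}
We have $\mu\bar z=\lambda^2+\mu\overline{\mu'}=z\overline{\mu'}$. Writing $v=v(z)$, we deduce that $\mu\bar v=v\overline{\mu'}$. Thus $v$ divides both $\mu\bar v$ and $\mu v$, and so it divides $\mu\xi$ for every $\xi$ in the ideal $(v,\bar v)$.

Write $v=a+b\varpi$, where $a$ and $b$ are coprime integers. Then $v-\bar v=b\mathfrak d$ and $\varpi\bar v-\bar\varpi v=a\mathfrak d$. Hence $\mathfrak d\in(v,\bar v)$, and $v$ divides $\mathfrak d\mu$. The last claim follows from $\lambda^2=\mu\bar\mu$.
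\end{proof}

\begin{lemma}\label{lem:nineteen}
A disc of radius $\lambda^{1/500}$ contains at most $19$ non-zero points $z\in\cE+\cE$ such that $|v(z)|>\lambda^{1/8}$.
\end{lemma}
\begin{proof}
Suppose that $z_1,\dots,z_{20}$ are distinct such points, and let $\mathfrak a_j$ be the ideal generated by $v(z_j)$. For non-negative integers $e_j$, we have
$$\sum_je_j\le\max_je_j+\sum_{j<l}\min(e_j,e_l).$$
Applying this to the exponents of each prime ideal, and taking norms, we get
$$\prod_j\mathrm N(\mathfrak a_j)\le\mathrm N\Big(\bigcap_j\mathfrak a_j\Big)\prod_{j<l}\mathrm N(\mathfrak a_j+\mathfrak a_l).$$
By Lemma \ref{lem:divides}, the ideal $\bigcap_j\mathfrak a_j$ contains $\mathfrak d\lambda^2$, so its norm is at most $|\mathfrak d|^2\lambda^4$. The ideal $\mathfrak a_j+\mathfrak a_l$ contains $z_j-z_l\neq0$, so its norm is at most $4\lambda^{1/250}$. There are $190$ pairs $j<l$, and $\mathrm N(\mathfrak a_j)>\lambda^{1/4}$ for each $j$. We obtain
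$$\lambda^5\le|\mathfrak d|^2\,4^{190}\,\lambda^{4.76},$$
which is false for $\lambda$ large.
\end{proof}

\begin{definition}
An ordered pair $(\mu,\mu')\in\cE^2$, with $z=\mu+\mu'$ and $w=\mu-\mu'$, is \emph{exceptional} if one of the following holds:
\begin{enumerate}
\item[(a)] $|z|\le\lambda^{0.3}$;
\item[(b)] $z\ne0$, $|v(z)|\le\lambda^{1/8}$ and $|w|\le\lambda^{0.72}$.
\end{enumerate}
Otherwise, it is \emph{ordinary}. These notions are symmetric in $\mu$ and $\mu'$.
\end{definition}

\begin{proposition}\label{prop:split}
For $\lambda$ large enough, the following holds.
\begin{enumerate}
\item For each $\mu\in\cE$, there are at most three $\mu'$ such that $(\mu,\mu')$ is exceptional.
\item At most $42$ ordinary pairs have their sum in a given disc of radius $\lambda^{1/500}$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. In case (a), the point $\mu'$ lies within $\lambda^{0.3}$ of $-\mu$. This leaves at most two choices, by Lemma \ref{lem:Jarnik}.

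In case (b), we have $|\sin\angle(\mu,z)|=|w|/(2\lambda)\le\frac12\lambda^{-0.28}$. Two sums $z,z'$ obtained in this way from the same $\mu$ therefore satisfy
$$|\sin\angle(z,z')|\le\lambda^{-0.28}<\tfrac12\lambda^{-1/4}.$$
By (\ref{eq:angle}), they are parallel. Thus $\mu$ determines the line $\R z$, and hence its mirror image $\mu'$. This leaves at most one choice.

2. By Lemma \ref{lem:nineteen}, at most $38$ of the ordinary pairs with sum $z$ in the disc have $|v(z)|>\lambda^{1/8}$. The other ones satisfy
$$|z|>\lambda^{0.3},\qquad|v(z)|\le\lambda^{1/8},\qquad|w|>\lambda^{0.72}.$$
If there are any, fix one of them, $(\mu,\mu')$. Let $(\xi,\xi')$ be any of them, with sum $z'$ and difference $w'$. We have
$$|\sin\angle(z,z')|\le\frac{|z-z'|}{|z|}\le2\lambda^{0.002-0.3}<\tfrac12\lambda^{-1/4},$$
so $z$ and $z'$ are parallel, by (\ref{eq:angle}). Hence $w$ and $w'$ are parallel too. After exchanging $\xi$ and $\xi'$ if necessary, they point in the same direction, and then
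$$|w-w'|=\frac{\big||z|^2-|z'|^2\big|}{|w|+|w'|}\le\frac{4\lambda\cdot2\lambda^{0.002}}{2\lambda^{0.72}}=4\lambda^{0.282}.$$
It follows that $|\mu-\xi|\le\frac12(|z-z'|+|w-w'|)\le\lambda^{0.3}$. By Lemma \ref{lem:Jarnik}, there are at most two choices for $\xi$, and $\xi'$ is the mirror image of $\xi$ in $\R z$. Taking the exchange into account, this gives at most $4$ ordered pairs.
\end{proof}

\subsubsection*{Proof of Theorem \ref{th:L4}}
\begin{proof}
For $p=(\mu,\mu')\in\cE^2$, write $c_p=a_\mu a_{\mu'}$ and $z_p=\mu+\mu'$. We have $\phi^2=P+Q$, where
$$P(x):=\sum_{p\text{ exceptional}}c_pe^{iz_p\cdot x},\qquad Q(x):=\sum_{p\text{ ordinary}}c_pe^{iz_p\cdot x}.$$
Since $|c_p|\le\frac12(|a_\mu|^2+|a_{\mu'}|^2)$, the first part of Proposition \ref{prop:split} gives $|P|\le3\|\phi\|^2$ everywhere.

Next, fix an ordinary pair $p$. By the second part of the proposition and the decay of $\widehat\nu$, we have
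$$\sum_{p'\text{ ordinary}}|\widehat\nu(z_p-z_{p'})|\le42+A|\cE|^2\lambda^{-\beta/500}.$$
By Lemma \ref{lem:dichotomy}, this is at most $49$ for $\lambda$ large. Using $|c_pc_{p'}|\le\frac12(|c_p|^2+|c_{p'}|^2)$, we deduce that
$$\int|Q|^2\dd\nu\le49\sum_p|c_p|^2\le49\|\phi\|^4 .$$
Therefore $\|\phi^2\|_{L^2(\nu)}\le(3+7)\|\phi\|^2$, as claimed.
\end{proof}

\section{Moments of the local weak limits}\label{sec:moments}
From now on, $\cC$ is a pinched arc, and $\Lambda$ is again an arbitrary lattice. We denote by $C_1$ the absolute constant of Lemma \ref{lem:twowaves}.

\subsection{The size of an eigenfunction on the arc}
By Lemma \ref{lem:Jarnik}, for $\lambda$ large, the relation $|\mu-\mu'|\le\lambda^{0.3}$ is an equivalence relation on $\cE$, whose classes have one or two elements. In each class $\alpha$, we choose a point $\mu_\alpha$, and we set
$$\theta_\alpha:=\frac{\mu_\alpha}\lambda,\qquad G_\alpha(x):=\sum_{\mu\in\alpha}a_\mu e^{i\mu\cdot x},\qquad M_\alpha:=\frac1L\int_0^L|G_\alpha(\gamma(s))|^2\dd s .$$
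We measure the size of $\phi$ on the arc by
$$\|\phi\|_\cC^2:=\sum_\alpha M_\alpha .$$

We call a class \emph{slow} if it has two elements, at distance at most $\eta_0:=1/(\kappa_0L^2)$ from each other. A given non-zero vector is the difference of at most two ordered pairs of $\cE$. The number of slow classes is therefore at most a constant $S=S(\cC,\Lambda)$.

Lemma \ref{lem:twowaves} gives
\begin{align}
\sup_s|G_\alpha(\gamma(s))|^2&\le C_1M_\alpha&&\text{for every class }\alpha,\label{eq:remez}\\
\sum_{\mu\in\alpha}|a_\mu|^2&\le C_1M_\alpha&&\text{if $\alpha$ is not slow.}\label{eq:notslow}
\end{align}
The non-zero vectors of $\Lambda$ have length bounded from below. So the same lemma shows that (\ref{eq:notslow}) also holds for slow classes, with a constant depending on $\cC$ and $\Lambda$. Hence
\begin{equation}\label{eq:norms}
\|\phi\|\le C(\cC,\Lambda)\|\phi\|_\cC .
\end{equation}
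In particular, Section \ref{sec:construction} applies to sequences normalised by $\|\phi_n\|_\cC=1$.

\subsection{The fourth moment and the spectrum}
\begin{proposition}\label{prop:limit}
There exists an absolute constant $C_2$ with the following property. Let $(\phi_n)$ be real eigenfunctions with $\lambda_n\to\infty$ and $\|\phi_n\|_\cC=1$, and let $X$ be the tangential process of one of their local weak limits along $\cC$. Then:
\begin{enumerate}
\item $\E[X(0)^4]\le C_2$.
\item There exists a probability measure $\varrho$ on $[-1,1]$ such that
$$\E[X(r)X(0)]=\int e^{ir\omega}\dd\varrho(\omega)\quad\text{for all }r,\qquad\varrho([-t,t])\le\frac{\pi C_1t}{\kappa_0L}\quad\text{for all }t>0 .$$
\end{enumerate}
\end{proposition}

The two points follow from the next two lemmas.

\begin{lemma}\label{lem:fourth}
There exists an absolute constant $C_2$ such that, if $\|\phi\|_\cC=1$ and $\lambda$ is large in terms of $\cC$ and $\Lambda$, we have
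$$\frac1L\int_0^L|\phi(\gamma(s))|^4\dd s\le C_2 .$$
\end{lemma}
\begin{proof}
Divide $\cC$ into finitely many arcs $J$ of length at most $\varepsilon$, and choose a point $x_J$ on each of them. For a slow class, write $G_\alpha(x)=g_\alpha(x)e^{i\mu_\alpha\cdot x}$. The function $g_\alpha$ has Lipschitz constant at most $\eta_0\|\phi\|$. We freeze it at $x_J$, and we set
$$\phi_J(x):=\sum_{\alpha\text{ slow}}g_\alpha(x_J)e^{i\mu_\alpha\cdot x}+\sum_{\alpha\text{ not slow}}G_\alpha(x).$$
This is a complex eigenfunction of frequency $\lambda$. By (\ref{eq:remez}) and (\ref{eq:notslow}), it satisfies $\|\phi_J\|^2\le C_1$.

On $J$, we have $|\phi-\phi_J|\le S\eta_0\varepsilon\|\phi\|$. By (\ref{eq:norms}), we may fix $\varepsilon$, depending only on $\cC$ and $\Lambda$, so that this is at most $1$. By Lemma \ref{lem:vdC}, Theorem \ref{th:L4} applies to the normalised arc length on each of the finitely many arcs $J$. For $\lambda$ large, the mean of $|\phi|^4$ on each $J$ is thus at most $C_2:=(\sqrt{10C_1}+1)^4$.
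\end{proof}

\begin{lemma}\label{lem:second}
Let $\phi$ be real, with $\|\phi\|_\cC=1$. There exists a probability measure $\varrho_\phi$ on $[-1,1]$, with $\varrho_\phi([-t,t])\le\pi C_1t/(\kappa_0L)$ for all $t>0$, such that for each fixed $r$,
$$\frac1L\int_0^L\phi\Big(\gamma(s)+\frac r\lambda\tau(s)\Big)\phi(\gamma(s))\dd s=\int e^{ir\omega}\dd\varrho_\phi(\omega)+O(\lambda^{-0.1}).$$
The implied constant depends only on $r$, $\cC$ and $\Lambda$.
\end{lemma}
\begin{proof}
Since $\phi$ is real, the left-hand side equals
$$\sum_{\mu,\mu'\in\cE}a_\mu\overline{a_{\mu'}}\,\frac1L\int_0^Le^{i(\mu-\mu')\cdot\gamma(s)}e^{ir\mu\cdot\tau(s)/\lambda}\dd s .$$
The last exponential is bounded in $C^1([0,L])$, uniformly in $\mu$. If $\mu$ and $\mu'$ are in different classes, the integral is therefore $O(\lambda^{-0.15})$, by Lemma \ref{lem:vdC}. These terms contribute $O(|\cE|\lambda^{-0.15}\|\phi\|^2)$. This is $O(\lambda^{-0.1})$, by Lemma \ref{lem:dichotomy} and (\ref{eq:norms}).

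If $\mu,\mu'\in\alpha$, we replace $\mu/\lambda$ by $\theta_\alpha$ in the last exponential. The total cost is $O(\lambda^{-0.7})$. What remains is $\int e^{ir\omega}\dd\varrho_\phi(\omega)$, where
$$\varrho_\phi:=\sum_\alpha\frac1L\int_0^L|G_\alpha(\gamma(s))|^2\,\delta_{\theta_\alpha\cdot\tau(s)}\dd s .$$
This measure has total mass $\|\phi\|_\cC^2=1$.

The angle of $\tau$ is monotone, has speed at least $\kappa_0$, and sweeps an interval of length at most $1$. If $|\theta_\alpha\cdot\tau(s)|\le t$, this angle lies within $\pi t/2$ of a direction orthogonal to $\theta_\alpha$. The set of such $s$ thus has measure at most $\pi t/\kappa_0$. By (\ref{eq:remez}), we get
$$\varrho_\phi([-t,t])\le\sum_\alpha C_1M_\alpha\,\frac{\pi t}{\kappa_0L}=\frac{\pi C_1t}{\kappa_0L}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
We pass to a subsequence along which $LM_\cC(\phi_n)$ converges to the given limit, and along which $\varrho_{\phi_n}$ converges weakly to some $\varrho$.

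The functional $f(0)^4$ is continuous and non-negative, so the first point follows from Lemma \ref{lem:fourth}. The functional $f(r\tau(s))f(0)$ is continuous and uniformly integrable, by (\ref{eq:UI}). Lemma \ref{lem:second} thus gives the covariance of $X$. The bound on $\varrho$ passes to the limit on open intervals, and then on closed ones, since it is continuous in $t$.
\end{proof}

Taking $r=0$ in Lemma \ref{lem:second} and using (\ref{eq:norms}), we recover the $L^2$ lower bound of \cite{BR12}, by essentially their argument. Together with Theorem \ref{th:L4} and H\"older's inequality, this gives the following.

\begin{corollary}
Let $\cC$ be a $C^2$ curve with nowhere vanishing curvature, and let $0<q\le4$. There exist $c,C>0$ such that all real eigenfunctions of large frequency satisfy
$$c\|\phi\|\le\|\phi\|_{L^q(\cC)}\le C\|\phi\| .$$
\end{corollary}

\section{Application to nodal intersections}\label{sec:nodal}
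We fix the absolute constant $b:=\frac14C_2^{-1/2}$, and we set
$$R:=\frac{\pi C_1}{b^2\kappa_0L}.$$
We first show that the limit changes sign on $[0,R]$ with a probability bounded from below. We do this by comparing the average of $|X|$ with the average of $X$, a device which goes back to Hardy and Littlewood \cite{HL}.

\begin{lemma}\label{lem:sign}
Let $X$ be as in Proposition \ref{prop:limit}. With probability at least $b^2/4$, we have
$$\max_{[0,R]}X>\frac b2\qquad\text{and}\qquad\min_{[0,R]}X<-\frac b2 .$$
\end{lemma}
\begin{proof}
We have $\E[X(0)^2]=1$ and $\E[X(0)^4]\le C_2$. By H\"older's inequality and stationarity, we get $\E|X(r)|\ge C_2^{-1/2}=4b$ for all $r$.

Let $Y:=\frac1R\int_0^RX(r)\dd r$. By stationarity and the second point of Proposition \ref{prop:limit},
$$\E[Y^2]\le\int\min\Big(1,\frac4{R^2\omega^2}\Big)\dd\varrho(\omega)=\int_0^1\varrho\Big(\Big\{|\omega|<\frac2{R\sqrt u}\Big\}\Big)\dd u\le\frac{4\pi C_1}{R\kappa_0L}=4b^2 .$$
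Hence $\E|Y|\le2b$.

Let $Y_+$ and $Y_-$ be the averages over $[0,R]$ of the positive and negative parts of $X$, and let $W:=\min(Y_+,Y_-)$. We have
$$2W=\frac1R\int_0^R|X(r)|\dd r-|Y|,$$
so that $\E[W]\ge b$. Also, $\E[W^2]\le\E[X(0)^2]=1$. By the Cauchy--Schwarz inequality,
$$b\le\E[W]\le\frac b2+\mathbb P\Big(W>\frac b2\Big)^{1/2}.$$
The event $\{W>b/2\}$ thus has probability at least $b^2/4$, and it implies both inequalities.
\end{proof}

We may now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{th:main}]
Set $c_0:=b^4/(12\pi C_1)$. Suppose for contradiction that there are real eigenfunctions $\phi_n\neq0$, with $\lambda_n\to\infty$, such that $N_\cC(\phi_n)<c_0\kappa_0L^2\lambda_n$. By (\ref{eq:norms}), we may normalise them by $\|\phi_n\|_\cC=1$. By Lemma \ref{lem:tight}, we may suppose that $LM_\cC(\phi_n)$ converges to a measure $m$.

For $\varepsilon>0$, let $U_\varepsilon$ be the set of $(s,f)$ for which there exist $r_+,r_-\in[0,R]$ such that $\pm f>b/2$ on the closed disc of radius $\varepsilon$ centred at $r_\pm\tau(s)$. These sets are open, and they increase as $\varepsilon$ decreases. Their union contains the event of Lemma \ref{lem:sign}. We can therefore fix $\varepsilon$ such that $m(U_\varepsilon)>b^2/5$.

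By the Portmanteau theorem, for $n$ large, the set
$$\Sigma_n:=\big\{s\in[0,L-R/\lambda_n];\ (s,\tilde\phi_{s,n})\in U_\varepsilon\big\}$$
has measure at least $b^2L/6$. For $n$ large, the error in (\ref{eq:taylor}) is also smaller than $\varepsilon$ for all $r\in[0,R]$. Hence, for each $s\in\Sigma_n$, the function $\phi_n\circ\gamma$ takes a value larger than $b/2$ and a value smaller than $-b/2$ on $[s,s+R/\lambda_n]$.

Take a maximal subset of $\Sigma_n$ whose points are more than $R/\lambda_n$ apart. The corresponding intervals $[s,s+R/\lambda_n]$ are disjoint, and each of them contains a sign change. By maximality, the closed intervals of length $2R/\lambda_n$ centred at these points cover $\Sigma_n$. Therefore
$$N_\cC(\phi_n)\ge\frac{b^2L}6\cdot\frac{\lambda_n}{2R}=c_0\kappa_0L^2\lambda_n,$$
which is a contradiction.
\end{proof}

\begin{remark}
The sign changes we find are stable. The same proof gives the same lower bound for the number of sign changes of $\phi-t$ along $\cC$, for every level $t$ with $|t|\le\frac b2\|\phi\|_\cC$.
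\end{remark}

\appendix
\numberwithin{equation}{section}
\section{Two estimates on curved arcs}\label{sec:app}
We write $\tau(s)=(\cos\vartheta(s),\sin\vartheta(s))$, so that $\vartheta'=\kappa$.

\begin{lemma}\label{lem:vdC}
Let $\cC$ be a $C^2$ curve with nowhere vanishing curvature. There exists $C>0$ such that, for all $\psi\in C^1([0,L])$ and all $\eta\ne0$,
$$\Big|\int_0^L\psi(s)e^{i\eta\cdot\gamma(s)}\dd s\Big|\le C\|\psi\|_{C^1}|\eta|^{-1/2}.$$
\end{lemma}
\begin{proof}
We may suppose that $|\eta|\ge1$. Let $\Phi=\eta\cdot\gamma$, so that $\Phi'=\eta\cdot\tau$ and $\Phi''=\kappa\,\eta\cdot\tau^\perp$. Since $\vartheta$ is monotone, we can divide $[0,L]$ into a bounded number of intervals, on each of which either $|\Phi'|\ge|\eta|/\sqrt2$ or $|\Phi''|\ge|\eta|\min|\kappa|/\sqrt2$.

In the first case, we integrate by parts and use $\Phi''=O(|\eta|)$. This gives the bound $O(\|\psi\|_{C^1}|\eta|^{-1})$. In the second case, we apply van der Corput's second derivative test \cite[Chapter VIII, \S1.2]{Stein}, whose proof only requires $\Phi\in C^2$.
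\end{proof}

\begin{lemma}\label{lem:twowaves}
There exists an absolute constant $C_1\ge1$ with the following property. Let $\cC$ be a pinched arc, let $\eta\in\R^2$ and $a,a'\in\C$, and let $g(s)=a+a'e^{i\eta\cdot\gamma(s)}$. Then both quantities
$$\sup_s|g(s)|^2\qquad\text{and}\qquad\min(1,|\eta|\kappa_0L^2)^2\,(|a|^2+|a'|^2)$$
are at most $\frac{C_1}L\int_0^L|g|^2\dd s$.
\end{lemma}
\begin{proof}
In this proof, $c$ and $C$ denote positive absolute constants. We may suppose that $\eta\ne0$. By homogeneity and symmetry, we may also suppose that $|a|=1$ and $|a'|=t\le1$. We then have
\begin{equation}\label{eq:modulus}
|g|^2=(1-t)^2+4t\sin^2(\Phi/2),\qquad\Phi=\eta\cdot\gamma+\text{constant}.
\end{equation}

Set $\Theta=\kappa_0L$ and $D=L\max|\Phi'|$. Let $d(s)\in[0,\pi/2]$ be the angle between $\tau(s)$ and the line orthogonal to $\eta$. Then $|\Phi'|=|\eta|\sin d$, so that
$$\frac2\pi|\eta|d\le|\Phi'|\le|\eta|d .$$
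The angle $\vartheta$ is monotone, has speed at least $\kappa_0$, and varies by at most $2\Theta\le1$. Hence the set $\{d<\Theta/6\}$ is empty or is an interval of length at most $L/3$. It therefore misses one of the intervals $[0,L/3)$ and $(2L/3,L]$, which we call $J$.

On $J$, we have $d\ge\Theta/6$, and so $\max d\le d+2\Theta\le13d$. It follows that
$$|\Phi'|\ge\frac D{21L}\quad\text{on }J,\qquad\text{and}\qquad D\ge\frac{|\eta|\kappa_0L^2}{3\pi}.$$
In particular, $\Phi$ is monotone on $J$, and $\Phi(J)$ is an interval of length at least $D/63$. On an interval of length $\ell$, the integral of $\sin^2(u/2)$ is at least $\ell/2-|\sin(\ell/2)|\ge c\ell\min(1,\ell)^2$. Since $|\Phi'|\le D/L$, a change of variables gives
\begin{equation}\label{eq:sin}
I:=\frac1L\int_0^L\sin^2(\Phi/2)\dd s\ge\frac1D\int_{\Phi(J)}\sin^2(u/2)\dd u\ge c\min(1,D)^2 .
\end{equation}

The function $\Phi$ varies by at most $D$. For all $s$ and $s'$, we thus have
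$$|\sin(\Phi(s')/2)|\le|\sin(\Phi(s)/2)|+\min(1,D).$$
Squaring, averaging over $s$ and using (\ref{eq:sin}), we obtain $\sup\sin^2(\Phi/2)\le CI$. By (\ref{eq:modulus}), this proves the first bound.

Finally, $(1-t)^2+4t\ge1$, so (\ref{eq:modulus}) and (\ref{eq:sin}) show that the mean of $|g|^2$ is at least $c\min(1,D)^2$. Together with the lower bound on $D$, this proves the second bound.
\end{proof}

\end{document}
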